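\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Measurable Isomorphisms of Substitution Shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{substitution dynamical systems, isomorphism problem, automorphisms, joinings, finitary codes}
\subjclass{Primary 37B10, 37A35, Secondary 37A05, 68R15}
\maketitle

\begin{abstract}
In this article we solve the measurable isomorphism problem for primitive substitution shifts which do not have discrete spectrum, with no assumption on lengths or on the substitution matrix. Two such shifts are measurably isomorphic if and only if they have a common almost everywhere one-to-one extension which is itself a primitive substitution shift, and this can be decided. Every measurable factor map between them is a finitary code from a computable finite list, followed by a limit of powers of the shift. Finally, we construct a primitive substitution shift with a continuum of pairwise non-isomorphic measurable factors, none of which has discrete spectrum.
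\end{abstract}

\section{Introduction}

In this article we ask when two primitive substitution shifts are isomorphic as measure preserving systems, and what measurable automorphisms and factors such a shift can have.

For substitutions of constant length these questions are well understood. M\"ullner and Yassawi \cite{MY} describe the automorphisms, including the measurable roots of the identity, and show that every infinite shift which is a topological factor is again conjugate to a constant length substitution shift. The bridge between the topological and measurable settings is a theorem of Host and Parreau \cite{HP}: between reduced constant length substitutions without discrete spectrum, measurable factor maps are sliding block codes. See also \cite{LM, Mentzen}, and \cite{Cabezas} for higher dimensions.

If the lengths are not constant, the topological theory survives. There are finitely many infinite shift factors up to conjugacy \cite{Durand00}, they are conjugate to substitution shifts \cite{DHS}, and conjugacy is decidable \cite{DL}. But the argument of Host and Parreau starts from the odometer factor, and a general substitution shift may be weakly mixing. The measurable results in the literature concern particular substitutions, such as Chacon's \cite{JRS} and those treated by Son \cite{Son}.

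We obtain a theorem of Host--Parreau type for all primitive substitutions. Systems with discrete spectrum are classified by their eigenvalues, which for substitutions were described by Host \cite{Host}, so suppose that $X_\theta$ does not have discrete spectrum. We show, in Theorem \ref{classification}, that $X_\theta$ and $X_\zeta$ are measurably isomorphic if and only if some primitive substitution shift is an almost everywhere one-to-one topological extension of both, and that an algorithm decides whether this is so. In particular, measurable isomorphism of weakly mixing primitive substitution shifts is decidable. Theorem \ref{factor-maps} describes the maps themselves: each is a finitary code from a computable finite list, composed with an element of the weak closure of the shift. For automorphisms this is an analogue of King's weak closure theorem \cite{King}, which does not extend to general systems of finite rank \cite{KL}. These results come from one statement about joinings, Theorem \ref{joinings}.

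Our strategy is to write a point above its image and to cut both into substituted words of the same order. If the same local picture occurs twice with slightly different offsets, then functions common to the two systems acquire an approximate period. This is the shearing mechanism of \cite{JRS} and of Ratner \cite{Ratner}, except that here the shear need not be bounded, so that it gives no invariance in the limit. We show instead that shearing at every level produces approximate periods of every size, and that these force discrete spectrum. Thus there are long ranges of levels with no shearing, and in such a range the local pictures generate a substitution. This last step is close to the balanced pair and overlap algorithms of Livshits \cite{Livshits} and Solomyak \cite{Solomyak}.

Can one also hope for a measurable version of the factor theorems of \cite{MY, DHS, Durand00}? One cannot. In Theorem \ref{wild} we exhibit a tower over a constant length substitution shift which has a continuum of non-isomorphic measurable factors without discrete spectrum. The same example shows that the weak closure cannot be omitted from Theorem \ref{factor-maps}. We leave open whether discrete spectrum itself is decidable; see Remark \ref{open}.

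\section{Preliminaries}

\subsection{Substitution shifts}

Throughout, $\theta$ and $\zeta$ are primitive substitutions on finite alphabets $\mathcal A$ and $\mathcal B$, whose shifts $(X_\theta,\sigma)$ and $(X_\zeta,\sigma)$ are infinite. Each shift is minimal and is equipped with its unique invariant probability measure. If $\lambda_\theta>1$ is the Perron eigenvalue of $\theta$, then for each nonempty word $u$ the ratio $|\theta^n(u)|/\lambda_\theta^n$ has a positive limit. A word $u$ with first letter $a$ is a {\em return word} if $ua$ belongs to the language of the shift. We use the following known facts.

\begin{thm}\label{known}
\begin{enumerate}[(i)]
\item {\rm \cite{Mosse}} For each $n$, every $x\in X_\theta$ equals $\sigma^i\theta^n(x')$ for a unique pair $x'\in X_\theta$, $0\leq i<|\theta^n(x'_0)|$.
\item {\rm \cite{DHS, DL}} There is a computable $C_0$ such that each word of length $L$ in the language occurs in all words of the language of length $C_0L$, and its cylinder has measure between $1/(C_0L)$ and $C_0/L$.
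\item {\rm \cite{Durand98, DHS}} A tower over $X_\theta$ whose height depends only on $x_0$ is topologically conjugate to a primitive substitution shift. So is every infinite shift which is a topological factor of such a tower.
\item {\rm \cite{Queffelec}} The system $X_\theta$ has finite spectral multiplicity.
\end{enumerate}
\end{thm}

By (i), a point $x$ partitions $\Z$ into the intervals occupied by the words $\theta^n(x'_j)$. We call these the {\em $n$-tiles} of $x$, and we call $x'_j$ the {\em letter} of the corresponding tile. Each $(n+1)$-tile is a union of $n$-tiles.

\subsection{Measurable maps and joinings}

A measurable factor map is {\em finitary} if it is continuous on a set of full measure. Let $\Aut(X_\theta,\sigma,\mu)$ be the group of measurable automorphisms. The {\em weak closure} $W(X_\theta)$ is the central subgroup consisting of the limits in measure of powers of $\sigma$. The system is {\em rigid} if $\sigma^{n_i}\to\Id$ in measure for some $n_i\to\infty$. In that case $W(X_\theta)$ is uncountable, and otherwise it equals $\langle\sigma\rangle$.

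A unitary operator of finite multiplicity is not equivalent to its restriction to a proper reducing subspace. So by Theorem \ref{known}(iv), if one factor of $X_\theta$ is strictly contained in another, then the two are not isomorphic. In particular, measurable endomorphisms of $X_\theta$ are invertible.

\begin{lem}\label{finitary}
Let $\rho:Z\to X$ be a topological factor map between primitive substitution shifts which is a measurable isomorphism. Then almost every point of $X$ has exactly one preimage, and $\rho^{-1}$ is finitary.
\end{lem}

\begin{proof}
Let $R$ be the radius of $\rho$. For large $L$, distinct preimages $z$ of $x$ define disjoint cylinders $z_{[-L-R,L+R]}$, all mapped into the cylinder $x_{[-L,L]}$. By Theorem \ref{known}(ii), the fibres of $\rho$ have bounded cardinality. Lifting the measure on $X$ uniformly to the fibres gives an invariant measure on $Z$, which is the only one. Hence almost all fibres are singletons. By compactness, $\rho^{-1}$ is continuous on the set of points with one preimage.
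\end{proof}

A {\em joining} is a $(\sigma\times\sigma)$-invariant probability measure $J$ on $X_\theta\times X_\zeta$. Its {\em translates} are the joinings $(\Id\times\sigma^s)J$. By invariance, given the pair $(x,y)$ as seen from the left end of the $n$-tile of $x$ containing the origin, the position of the origin in that tile is uniform.

We regard $L^2(X_\theta)$ and $L^2(X_\zeta)$ as subspaces of $L^2(J)$. We write $T$ for the Koopman operator, $\nu_f$ for the spectral measure of $f$ on $\R/\Z$, and $\mathcal K$ for the closed span of the eigenfunctions of $X_\zeta$. We call $J$ {\em essential} if $L^2(X_\theta)\cap L^2(X_\zeta)$ is not contained in $\mathcal K$. For example, the graph of a factor map $X_\theta\to X_\zeta$ is essential unless $X_\zeta$ has discrete spectrum.

\section{Synchronisations of two substitutions}

In this section we describe the finite objects that will encode factor maps. Let $d=|\mathcal A|+|\mathcal B|$. Maps defined on letters are extended by concatenation.

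\begin{definition}\label{sync}
A {\em synchronisation} $\Sigma$ of $\theta$ and $\zeta$ consists of integers $k\geq1$ and $n\geq 0$, a primitive substitution $\Theta$ on a finite alphabet $\mathcal C$, and maps $\alpha:\mathcal C\to\mathcal A$, $v,\pi:\mathcal C\to\mathcal B^*$ and $D:\mathcal C\to\Z$, such that for every two-letter word $ee'$ in the language of $\Theta$,
\begin{align}
\alpha(\Theta(e))&=\theta^k(\alpha(e)),\label{S1}\\
\pi(e)\,v(\Theta(e))&=\zeta^k(v(e))\,\pi(e'),\label{S2}\\
D(e')-D(e)&=|\theta^n(\alpha(e))|-|\zeta^n(v(e))|.\label{S3}
\end{align}
The words $v(e)$ and $\pi(e)$ may be empty.
\end{definition}

By \eqref{S1}, $\alpha$ maps $X_\Theta$ onto $X_\theta$. By \eqref{S3}, $v(\xi)$ is bi-infinite for $\xi\in X_\Theta$. These sequences generate a minimal shift, which by \eqref{S2} contains every $\zeta^{jk}(v(\xi))$, and so equals $X_\zeta$. Define
\[
F(\xi)=\bigl(\theta^n(\alpha(\xi)),\ \sigma^{D(\xi_0)}\zeta^n(v(\xi))\bigr)\in X_\theta\times X_\zeta .
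\]
Equation \eqref{S3} says that $F(\sigma\xi)$ is $F(\xi)$ shifted $|\theta^n(\alpha(\xi_0))|$ times. Thus $F$ extends to a topological factor map from the tower of this height over $X_\Theta$ onto a shift $Z_\Sigma\subset X_\theta\times X_\zeta$. We call $\Sigma$ {\em faithful} if this factor map is injective. By Theorem \ref{known}(iii), $Z_\Sigma$ is conjugate to a primitive substitution shift. Its invariant measure is a joining, which we denote by $J_\Sigma$.

\begin{lem}\label{normal-form}
By changing only $n$ and $D$, any synchronisation can be turned into one in which $n<(d+1)k$ and $\min D=0$. This replaces $J_\Sigma$ by a translate and preserves faithfulness.
\end{lem}

\begin{proof}
The graph on $\mathcal C$ whose edges are the two-letter words of $\Theta$ is strongly connected. So \eqref{S3} can be solved for $D$ if and only if $|\theta^n(\alpha(w))|=|\zeta^n(v(w))|$ for every cycle $w$. The solution is unique up to a constant, and changing the constant translates $J_\Sigma$.

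If $D$ is a solution for $n$, then by \eqref{S1} and \eqref{S2}, $D(\Theta(e)_0)+|\zeta^n(\pi(e))|$ is a solution for $n+k$. The corresponding map is $F\circ\Theta$, so $J_\Sigma$ is unchanged, and so is faithfulness, by Theorem \ref{known}(i) for $\Theta$. Now let $n_0\in[0,k)$ be the residue of $n$. For each cycle $w$, the sequence
\[ j\mapsto|\theta^{n_0+jk}(\alpha(w))|-|\zeta^{n_0+jk}(v(w))| \]
is eventually zero and satisfies a linear recurrence of order $d$. It therefore vanishes for $j\geq d$, and we may take $n=n_0+dk$.
\end{proof}

The next lemma is a relative form of Dekking's criterion \cite{Dekking}. We say that $\Sigma$ has a {\em coincidence} if for some $a\in\mathcal A$ and some $j$ and $i$, the letter $\Theta^j(e)_i$ is the same for all $e\in\alpha^{-1}(a)$. This is decidable, since the sets $\{\Theta^j(e)_i:e\in\alpha^{-1}(a)\}$ are the subsets of $\mathcal C$ reachable from the sets $\alpha^{-1}(a)$ by the operations $E\mapsto\{\Theta(e)_i:e\in E\}$.

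\begin{lem}\label{coincidence}
If $\Sigma$ has a coincidence, then $J_\Sigma$ is the graph of a finitary factor map $\Psi_\Sigma:X_\theta\to X_\zeta$. Conversely, if $\Sigma$ is faithful and $J_\Sigma$ is the graph of a measurable factor map, then $\Sigma$ has a coincidence.
\end{lem}

\begin{proof}
The map from the tower over $X_\Theta$ to $X_\theta$ is a measurable isomorphism exactly when $\alpha:X_\Theta\to X_\theta$ is one. In view of Lemma \ref{finitary}, it suffices to show that this is equivalent to having a coincidence.

The $j$-tiles of $\xi$ are the $jk$-tiles of $\alpha(\xi)$. Condition on the letter $a$ of the $jk$-tile of $\alpha(\xi)$ containing the origin, and on the position $i$ of the origin in it. As $j\to\infty$, these partitions increase to the whole $\sigma$-algebra of $X_\theta$. Conditionally, $\xi_0=\Theta^j(e)_i$, where each $e\in\alpha^{-1}(a)$ occurs with probability proportional to its frequency in $X_\Theta$. If there is no coincidence, then $\xi_0$ always takes two values with conditional probability bounded below, so it is not a function of $\alpha(\xi)$. If there is one, then $\xi_0$ is determined by $(a,i)$ as soon as the nested tiles containing the origin pass through the coincidence at some level below $j$. By primitivity, the probability of this tends to one.
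\end{proof}

\section{Essential joinings and approximate periods}

Our goal in this section is the following.

\begin{thm}\label{joinings}
If $X_\theta$ and $X_\zeta$ have an essential joining, then $\lambda_\theta$ and $\lambda_\zeta$ are multiplicatively dependent. If $\lambda_\theta=\lambda_\zeta$, then one can compute a finite set $\mathcal S$ of synchronisations such that every ergodic essential joining is a weak limit of translates of $J_\Sigma$, for some faithful $\Sigma\in\mathcal S$.
\end{thm}

We fix a joining $J$ and prove some preliminary lemmas.

\subsection{Approximate periods}

\begin{definition}
An integer $s$ is a {\em $(C,L)$-period} if
\[ \|T^sg-g\|\leq C\,\|f-g\| \]
in $L^2(J)$, for all functions $f$ on $X_\theta$ and $g$ on $X_\zeta$ which depend only on the coordinates in $[0,L)$. The number $L$ is a {\em $C$-periodic scale} if there is a $(C,L)$-period $s$ with $L/C\leq|s|\leq CL$.
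\end{definition}

For such an $s$ we also have $\|T^sf-f\|\leq(C+2)\|f-g\|$. An integer combination of $(C,L)$-periods is a $(C',L)$-period, where $C'$ depends only on $C$ and the coefficients. A $(C,L)$-period is a $(C,L')$-period for all $L'\leq L$. Thus if there are $C$-periodic scales $L_i\to\infty$ with $L_{i+1}/L_i$ bounded, then all large scales are $C'$-periodic for some $C'$.

\begin{prop}\label{fourier}
If for some $C$ all large scales are $C$-periodic, then $J$ is not essential.
\end{prop}

\begin{proof}
We show that $\dist(g,\mathcal K)\leq C'\|f-g\|$ for all $f\in L^2(X_\theta)$ and $g\in L^2(X_\zeta)$. Here and below, $c$ and $C'$ denote positive constants depending only on $C$. By density, and after shifting, we may assume that $f$ and $g$ depend on the coordinates in $[0,2^{m-1})$, with $m$ large. For $n\geq m$ let $s_n$ be a $(C,2^n)$-period with $2^n/C\leq|s_n|\leq C2^n$, and put $\phi_n(\omega)=|1-e^{2\pi is_n\omega}|^2$. With $k=2^{n-2}$, let
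\[ Q_n(\omega)=\frac{1-e^{2\pi ik\omega}}{k}\sum_{0\leq t<k}e^{2\pi it\omega}. \]
Write $|\omega|$ for the distance to $0$ in $\R/\Z$. Since $|Q_n(\omega)|$ is bounded by a constant times $\min(2^n|\omega|,(2^n|\omega|)^{-1})$, we have
\begin{equation}\label{square-function}
\sum_{n\geq m}|Q_n(\omega)|^2\leq C'(1+2^m|\omega|)^{-2}.
\end{equation}
For each $\omega'$, the polynomial in $T$ with multiplier $Q_n(\cdot-\omega')$ sends $f$ and $g$ to functions of the coordinates in $[0,2^n)$. Hence
\begin{equation}\label{localised}
\int|Q_n(\omega-\omega')|^2\phi_n(\omega)\,d\nu_g(\omega)\leq C^2\int|Q_n(\omega-\omega')|^2\,d\nu_{f-g}(\omega).
\end{equation}

Divide the circle into $\lceil C2^{m+1}\rceil$ equal arcs. If $\omega\neq\omega'$ lie in one arc $A$, then for some $n\geq m$ we have $\frac1{4C}<2^n|\omega-\omega'|\leq\frac1{2C}$. For this $n$, the number $|s_n||\omega-\omega'|$ lies between $\frac1{4C^2}$ and $\frac12$, so that
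\[ |Q_n(\omega-\omega')|^2\bigl(\phi_n(\omega)+\phi_n(\omega')\bigr)\geq c. \]
Let $\nu\leq\nu_g$ be the continuous part of $\nu_g$. We sum over $n$ and integrate over $A\times A$ with respect to $\nu\times\nu$, which does not charge the diagonal. By symmetry, \eqref{localised} and \eqref{square-function},
\begin{align*}
c\,\nu(A)^2&\leq2\int_A\sum_{n\geq m}\int|Q_n(\omega-\omega')|^2\phi_n(\omega)\,d\nu_g(\omega)\,d\nu(\omega')\\
&\leq C'\nu(A)\int\bigl(1+2^m\dist(\omega,A)\bigr)^{-2}\,d\nu_{f-g}(\omega).
\end{align*}
Dividing by $\nu(A)$ and summing over the arcs gives $\nu(\R/\Z)\leq C'\|f-g\|^2$. The left side equals $\dist(g,\mathcal K)^2$.
\end{proof}

One period at a given scale makes all return times of that scale into periods.

\begin{lem}\label{returns}
Let $u$ be a return word for $\theta$ and let $L$ be a $C$-periodic scale. Suppose that $(C+2)L\leq|\theta^n(a)|\leq C'L$ for all $a\in\mathcal A$. Then $|\theta^n(u)|$ is a $(C'',L)$-period, where $C''$ does not depend on $n$ or $L$. The same holds for $\zeta$.
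\end{lem}

\begin{proof}
Let $s$ be the period given by the hypothesis, let $r=|\theta^n(u)|$, and let $a$ be the first letter of $u$. The word $\theta^n(ua)$ begins and ends with $\theta^n(a)$, and by Theorem \ref{known}(ii) it occurs in each $x$ within distance $O(L)$ of the origin. So $T^rf-f$ vanishes at $\sigma^tx$ for $|s|$ consecutive values of $t=O(L)$. One of these values is $js$, with $|j|$ at most a constant $j_0$. Thus, pointwise,
\[ |T^rf-f|\leq\sum_{|j|\leq j_0}\bigl|(T^r-1)(T^{js}-1)f\bigr| , \]
and the $j$-th term has norm at most $2|j|(C+2)\|f-g\|$. Finally $\|T^rg-g\|\leq\|T^rf-f\|+2\|f-g\|$. For $\zeta$ we argue directly with $g$.
\end{proof}

\subsection{Colours and slips}

Write $\lambda=\lambda_\theta$. Given $n$, let $n'$ be the largest integer with $\lambda_\zeta^{n'}\leq\lambda^n$. There is a computable $C_1$ such that all $n$-tiles of $x\in X_\theta$ and all $n'$-tiles of $y\in X_\zeta$ have length between $\lambda^n/C_1$ and $C_1\lambda^n$. Take $C_0$ in Theorem \ref{known}(ii) valid for both shifts, and put $\varepsilon=1/(20C_0C_1)$.

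\begin{definition}
Let $I=[p,q)$ be an $n$-tile of $x$. Its {\em anchor} is the left endpoint $p'$ of the $n'$-tile of $y$ containing $p$, and its {\em offset} is $p-p'$. Its {\em colour} is the triple
\[ \bigl(a,\ w,\ \lfloor(p-p')/(\varepsilon\lambda^n)\rfloor\bigr), \]
where $a$ is the letter of $I$ and $w$ lists the letters of the $n'$-tiles of $y$ which meet $[p,q]$.
\end{definition}

Colours belong to a finite set which does not depend on $n$. Let $M$ be a computable bound for its size and for the lengths of the words $w$.

Suppose that a later $n$-tile $I_1$ has the same colour as $I$. Let $u$ list the letters of the $n$-tiles of $x$ between the left endpoints of $I$ and $I_1$, and let $u'$ list the letters of the $n'$-tiles of $y$ between their anchors. The offsets differ by
\begin{equation}\label{slip}
s=|\theta^n(u)|-|\zeta^{n'}(u')|,\qquad |s|<\varepsilon\lambda^n .
\end{equation}
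In particular $u'$ is nonempty, and both $u$ and $u'$ are return words. If $s\neq0$ we say that $I$ {\em slips along $(u,u')$}.

\begin{lem}\label{slip-period}
Let $n$ be large. If the $n$-tile containing the origin slips along $(u,u')$ with $J$-probability at least $c$, then the integer $s$ in \eqref{slip} is a $(C,\varepsilon\lambda^n)$-period, where $C$ depends only on $c$ and $C_0$.
\end{lem}

\begin{proof}
Put $L=\varepsilon\lambda^n$ and $r=|\theta^n(u)|$. Let $f$ and $g$ depend on the coordinates in $[0,L)$, and let $h=f-g$. With probability at least $c/3$, the origin lies in the first half of a tile $I$ which slips along $(u,u')$. The word $x_I$ then recurs $r$ places later, and $y_I$ recurs $r-s$ places later. So for $L\leq t\leq(3C_0+1)L$ we have $f(\sigma^{t+r}x)=f(\sigma^tx)$ and $g(\sigma^{t+r}y)=g(\sigma^{t+s}y)$, whence
\[ (T^sg-g)(\sigma^ty)=(T^th-T^{t+r}h)(x,y). \]
The function $T^sg-g$ depends on at most $2L+1$ consecutive coordinates. By Theorem \ref{known}(ii), the mean square of the left side over these $t$ is at least $\|T^sg-g\|^2/(2C_0^2)$, for every $y$. Integrating over our event gives $c\,\|T^sg-g\|^2\leq24C_0^2\|h\|^2$.
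\end{proof}

\begin{lem}\label{dependent}
If $\lambda_\theta$ and $\lambda_\zeta$ are multiplicatively independent, then $J$ is not essential.
\end{lem}

\begin{proof}
Among any $M+1$ consecutive $n$-tiles, two have the same colour, and the corresponding $(u,u')$ belongs to a fixed finite set. For these pairs, $|s|/\lambda^n$ is bounded below for large $n$, provided that $\lambda^n/\lambda_\zeta^{n'}$ avoids a small neighbourhood of a certain finite set. Since $\log\lambda/\log\lambda_\zeta$ is irrational, this holds for a set of $n$ with bounded gaps. By Lemma \ref{slip-period}, $\varepsilon\lambda^n$ is a $C$-periodic scale for these $n$, with $C$ fixed. Now apply Proposition \ref{fourier}.
\end{proof}

For the rest of this section we assume that $\lambda_\theta=\lambda_\zeta$, so that $n'=n$. We call an $N$-tile {\em $K$-balanced} if for each $n\in[N-K,N]$, any two $n$-tiles in it with the same colour have the same offset.

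\begin{prop}\label{balanced}
Let $J$ be essential and let $K\geq1$. For infinitely many $N$, the $N$-tile containing the origin is $K$-balanced with probability at least $1/2$.
\end{prop}

\begin{proof}
Suppose not. Then there are slips near every large level. The difficulty is that a slip may be much shorter than the tiles which produce it, at a rate that varies with the level. In this proof $C$, and the constants implicit in $\asymp$, are independent of $N$ and $L$.

A tile which is not $K$-balanced contains a slipping $(N-j)$-tile, where $j\leq K$ and $(u,u')$ belongs to a fixed finite set. By Lemma \ref{slip-period} there are therefore finitely many sequences
\[ h(N)=|\theta^{N-j}(u)|-|\zeta^{N-j}(u')|, \]
with $u$ and $u'$ return words, such that for each large $N$ one of the numbers $h(N)$ is a nonzero $(C,\lambda^N/C)$-period. By van der Waerden's theorem, within a bounded distance of each large $N$ there is an arithmetic progression of length $2d$, with bounded difference $k$, along which the same $h$ works.

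The restriction of $h$ to the residue class of this progression is an integer sequence which satisfies a monic linear recurrence of order $d$, whose characteristic roots have modulus at most $\lambda^k$. It has a nonzero term of index greater than $d$, so it is not eventually zero. Its minimal polynomial thus has an irreducible factor $\chi$ with $\chi(0)\neq0$. Applying the complementary factor to the sequence, we get an integer sequence $(\tau_l)$ with minimal polynomial $\chi$. Each $\tau_l$ is a fixed integer combination of $d$ consecutive terms of the restriction of $h$. The roots of $\chi$ are simple and their product is a nonzero integer, so
\begin{equation}\label{growth}
\max_{l\leq l'<l+d}|\tau_{l'}|\asymp\lambda^{\gamma kl}\quad\text{for some }\gamma\in[0,1].
\end{equation}
Only finitely many sequences $\tau$ arise; let $\Gamma$ be the set of their exponents $\gamma$. We have shown:
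\begin{enumerate}[(a)]
\item for each large $N$ there are $\gamma\in\Gamma$ and a $(C,\lambda^N/C)$-period $s$ with $|s|\asymp\lambda^{\gamma N}$.
\end{enumerate}
If $\gamma=0$ for infinitely many $N$, then a fixed $s\neq0$ is a $(C,L)$-period for all $L$. Every function in $L^2(X_\theta)\cap L^2(X_\zeta)$ is then $T^s$-invariant, and so lies in $\mathcal K$, a contradiction. We may therefore remove $0$ from $\Gamma$. Next we claim:
\begin{enumerate}[(a)]
\setcounter{enumi}{1}
\item for {\em every} $\gamma\in\Gamma$ and every $C$ there is a $C'$ such that, if $L$ is a large $C$-periodic scale, then there is a $C'$-periodic scale $L'\asymp L^\gamma$.
\end{enumerate}
Take a sequence $\tau$ with exponent $\gamma$, and choose $l$ so that $\lambda^{kl}/L$ is large but bounded. The numbers $\tau_l,\ldots,\tau_{l+d-1}$ are bounded integer combinations of return times to which Lemma \ref{returns} applies, so they are $(C',L)$-periods. By \eqref{growth} one of them, $s$, satisfies $|s|\asymp L^\gamma$, and we take $L'=\min(L,|s|)$.

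Given $N$, (a) provides a periodic scale $\asymp\lambda^{\gamma N}$. We now apply (b) once for each of the other elements of $\Gamma$. Whichever $\gamma$ we started from, we arrive at a $C$-periodic scale $\asymp\lambda^{\bar\gamma N}$, where $\bar\gamma$ is the product of all the elements of $\Gamma$. Hence all large scales are periodic with a uniform constant, and this contradicts Proposition \ref{fourier}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{joinings}]
The first statement is Lemma \ref{dependent}. Let $\lambda_\theta=\lambda_\zeta$, let $J$ be ergodic and essential, and put $K=2^{M+M^2}$. By Proposition \ref{balanced} there is a pair $(x,y)$, generic for $J$ in both directions, such that for infinitely many $N$ the $N$-tile $I_N$ containing the origin is $K$-balanced. Fix such an $N$.

For $n\in[N-K,N]$, let $G_n$ be the directed graph whose vertices are the colours of the $n$-tiles in $I_N$, with an edge $ee'$ when consecutive $n$-tiles in $I_N$ have colours $e$ and $e'$. By the choice of $K$, there are two levels in this range with $G_n=G_{n+k}=G$.

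For a vertex $e=(a,w,i)$, let $\alpha(e)=a$, let $v(e)$ be $w$ without its last letter, and let $D(e)$ be the common offset of the $n$-tiles in $I_N$ of colour $e$. The word $v(e)$ lists the tiles of $y$ from the anchor of such a tile to the anchor of the next, so \eqref{S3} holds on the edges of $G$. The $(n+k)$-tiles in $I_N$ of colour $e$ also have a common offset, so they are all subdivided in the same way, as are the tiles of $y$ which meet them. Take one of them. Let $\Theta(e)$ list the colours of its $n$-tiles, and let $\pi(e)$ list the letters of the $n$-tiles of $y$ from its anchor to the anchor of its first $n$-tile. Then $\Theta$ maps paths in $G$ to paths in $G$, and \eqref{S1} holds. So does \eqref{S2}: for consecutive $(n+k)$-tiles of colours $e$ and $e'$, both sides list the $n$-tiles of $y$ from the anchor of the first to the anchor of the first $n$-tile of the second.

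For some $l\leq M$, the substitution $\Theta^l$ restricts to a primitive substitution on a set $\mathcal C$ of vertices. Iterating \eqref{S1} and \eqref{S2} gives the same relations for $\Theta^l$ and $kl$, with new words $\pi(e)$ whose lengths have a computable bound. We obtain a synchronisation $\Sigma_N$.

If $\xi$ is a point of its shift, then $v(\xi)$ begins with the word $w$ in the colour $\xi_0$, because along an edge the last letter of one such word is the first letter of the next. This has two consequences. First, by Theorem \ref{known}(i), $\xi$ is the sequence of colours of the $n$-tiles of $F(\xi)$, so $\Sigma_N$ is faithful. Second, $F(\xi)$ is a concatenation of words $(x,y)_I$, where $I$ is an $n$-tile in $I_N$. These intervals have length $\asymp\lambda^N$ and lie within $O(\lambda^N)$ of the origin. As $(x,y)$ is generic, their empirical measures tend to $J$, and therefore $J_{\Sigma_N}\to J$.

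All the data of $\Sigma_N$ other than $n$ and $D$ range over a finite set which can be computed from $\theta$ and $\zeta$. Let $\mathcal S$ consist of the synchronisations with such data which are normalised as in Lemma \ref{normal-form}. It is finite and computable, and each $J_{\Sigma_N}$ is a translate of $J_\Sigma$ for a faithful $\Sigma\in\mathcal S$. One $\Sigma$ occurs for infinitely many $N$, and the result follows.
\end{proof}

\section{Measurable factor maps, isomorphisms and automorphisms}

\begin{thm}\label{factor-maps}
Let $\theta$ and $\zeta$ be primitive substitutions, and suppose that $X_\zeta$ does not have discrete spectrum. One can compute a finite, possibly empty, list of finitary factor maps $\Psi_1,\ldots,\Psi_m:X_\theta\to X_\zeta$, each given by a synchronisation of powers of $\theta$ and $\zeta$, such that the measurable factor maps from $X_\theta$ to $X_\zeta$ are exactly the maps
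\[ S\circ\Psi_i,\qquad S\in W(X_\zeta),\quad 1\leq i\leq m. \]
\end{thm}

\begin{proof}
The numbers $\lambda_\theta$ and $\lambda_\zeta$ are multiplicatively dependent exactly when they are powers of one algebraic integer $\beta>1$ in $\mathbb Q(\lambda_\theta,\lambda_\zeta)$. All conjugates of such a $\beta$ have modulus at most $\lambda_\theta$, so there are finitely many candidates to test. If there is no $\beta$, the list is empty by Theorem \ref{joinings}. Otherwise we replace $\theta$ and $\zeta$ by powers with the same Perron eigenvalue, and we list the maps $\Psi_\Sigma$ of Lemma \ref{coincidence} for those $\Sigma\in\mathcal S$ which have a coincidence.

Let $\Phi$ be a measurable factor map. Its graph is an ergodic essential joining, so it is the limit of translates $(\Id\times\sigma^{s_i})J_\Sigma$ with $\Sigma\in\mathcal S$ faithful. Let $E:L^2(X_\zeta)\to L^2(X_\theta)$ be the conditional expectation defined by $J_\Sigma$. For each $g$, the functions $ET^{s_i}g=T^{s_i}Eg$ converge weakly to $g\circ\Phi$. Hence $\|Eg\|\geq\|g\|$, which means that $g$ is $J_\Sigma$-almost surely a function of the first coordinate. Thus $J_\Sigma$ is a graph, and $\Sigma$ has a coincidence by Lemma \ref{coincidence}.

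Now $g\circ\sigma^{s_i}\circ\Psi_\Sigma\to g\circ\Phi$ weakly, and so in norm, since the norms are equal. Therefore $(T^{s_i}g)$ is a Cauchy sequence, and so is $(T^{-s_i}g)$. It follows that $\sigma^{s_i}$ converges to some $S\in W(X_\zeta)$, and $\Phi=S\circ\Psi_\Sigma$.
\end{proof}

\begin{thm}\label{classification}
Let $\theta$ and $\zeta$ be primitive substitutions, and suppose that $X_\theta$ does not have discrete spectrum. The following are equivalent.
\begin{enumerate}[(i)]
\item $X_\theta$ and $X_\zeta$ are measurably isomorphic.
\item There is an isomorphism $X_\theta\to X_\zeta$ which is finitary and has a finitary inverse.
\item There is a primitive substitution shift with topological factor maps onto $X_\theta$ and $X_\zeta$, under each of which almost every point has exactly one preimage.
\end{enumerate}
There is an algorithm which, given such $\theta$ and $\zeta$, decides whether these conditions hold.
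\end{thm}

\begin{proof}
By Lemma \ref{finitary}, (iii) implies (ii), which implies (i). If $\Phi$ is a measurable isomorphism, then $X_\zeta$ does not have discrete spectrum, and $\Phi=S\circ\Psi_\Sigma$ by Theorem \ref{factor-maps}. Thus $\Psi_\Sigma$ is an isomorphism, so both coordinate projections of $Z_\Sigma$ are measurable isomorphisms. Lemma \ref{finitary} gives (iii).

The algorithm computes the lists of Theorem \ref{factor-maps} for $(\theta,\zeta)$ and for $(\zeta,\theta)$, and accepts when both are nonempty. It accepts if (i) holds. Conversely, if there are factor maps in both directions, then their composition is an endomorphism of $X_\theta$. This is invertible, so (i) holds.
\end{proof}

Taking $\zeta=\theta$ in Theorem \ref{factor-maps}, we deduce the following.

\begin{cor}\label{automorphisms}
Suppose that $X_\theta$ does not have discrete spectrum. Then $\Aut(X_\theta,\sigma,\mu)$ is a finite union of cosets of $W(X_\theta)$, each represented by a computable finitary automorphism. If $X_\theta$ is not rigid, then every measurable automorphism is finitary.
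\end{cor}

\begin{example}
The assumption on the spectrum is needed. Substitutions of constant lengths $6$ and $12$, with height one and column number one, are both measurably isomorphic to the odometer $\Z_2\times\Z_3$ \cite{Dekking}. They are not topological factors of a common primitive substitution shift, by the dynamical form of Cobham's theorem \cite{Durand08}. Also, ``finitary'' cannot be replaced by ``continuous''. As observed in \cite{MY}, the substitution $a\mapsto aac$, $b\mapsto bca$, $c\mapsto bba$ has a measurable automorphism which is not a sliding block code.
\end{example}

\begin{remark}\label{open}
The algorithm of Theorem \ref{classification} terminates whatever the spectrum. If it accepts, the shifts are isomorphic. If it rejects, then either they are not isomorphic or both have discrete spectrum. We do not know whether one can decide if an arbitrary primitive substitution has discrete spectrum.
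\end{remark}

\section{A substitution shift with a continuum of measurable factors}

In Theorem \ref{factor-maps} the target is assumed to be a substitution shift. We now show that a measurable factor need not be one.

\begin{thm}\label{wild}
There is a primitive substitution shift $X$ with a continuum of pairwise non-isomorphic measurable factors, none of which has discrete spectrum. All but countably many of them are not isomorphic to any primitive substitution shift. Moreover $X$ is rigid, so that $W(X)$ is uncountable.
\end{thm}

In our example, recovering a point from its image in an odometer amounts to solving a recursion on a tree, and information is lost at infinity. The same phenomenon underlies the continuous products of Tsirelson and Vershik \cite{TV} and the failure of endogeny in \cite{AB}.

Let $B=2^{18}$ and $q=B^4$. For $0\leq u<q$, let $u^{(0)},\ldots,u^{(3)}$ be its base $B$ digits, least significant first. We call $u$ {\em exceptional} if $u^{(3)}=B-1$, that is, if $u\geq q-B^3$. For $a\in\{-1,0,1\}$ put
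\[
\delta(a,u)=\begin{cases}(u^{(0)}+u^{(1)})\bmod 2&\text{if }0\leq u<q-B^3,\\
a\cdot\max(0,\,u-q+B)&\text{if }q-B^3\leq u\leq q,\end{cases}
\]
and define a length $q$ substitution on $\{-1,0,1\}$ by $\eta(a)_u=\delta(a,u+1)-\delta(a,u)$. Each $\eta(a)$ contains all three letters and the word $00$. The letters of $\eta^m(a)$ sum to $aB^m$, so $X_\eta$ is infinite. Let $X$ be the tower over $X_\eta$ of height $q+B\xi_0$. By Theorem \ref{known}(iii) it is conjugate to a primitive substitution shift.

Consider a point $(\xi,t)\in X$. For $m\geq1$, let $a_m$ be the letter of the $(m-1)$-tile of $\xi$ containing the origin, let $u_m$ be the index of this tile within its $m$-tile, and put $\delta_m=\delta(a_{m+1},u_m)$. The word $\eta^{m-1}(a)$ has total height $q^m+aB^m$, so our point lies $t+\sum_{m\leq n}(u_mq^m+\delta_mB^m)$ steps after the start of its $n$-tile. Hence the $2$-adic integer
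\[
P=t+U+\sum_{m\geq1}\delta_mB^m,\qquad\text{where}\quad U=\sum_{m\geq1}u_mq^m=\sum_{j\geq4}U_jB^j,
\]
satisfies $P\circ\sigma=P+1$ almost everywhere. We call $u_m$ a {\em block}; its digits are $U_{4m},\ldots,U_{4m+3}$.

On the base $\{t=0\}$ the digits are independent and uniform, and on $X$ their law has density at most $2$ with respect to this. If $u_m$ is not exceptional, then it determines $a_m$ and $\delta_m$. In general, $a_m$ and $\delta_m$ are determined by the blocks from $u_m$ up to the first one which is not exceptional. For $1<\tau<4$ define
\[
\mathcal N_\tau=\bigcup_{i\geq1}[4^i,\tau4^i),\qquad
\mathcal F_\tau=\bigcap_n\mathcal F_{\tau,n},
\]
where $\mathcal F_{\tau,n}$ is the complete $\sigma$-algebra generated by $P$ and the digits $U_j$ with $j\in\mathcal N_\tau$ and $j\geq n$. Almost surely the shift changes only finitely many digits, so the $\mathcal F_\tau$ form an increasing family of factors of $X$.

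\begin{lem}\label{distinct}
If $\tau<\tau'$, then $\mathcal F_\tau\neq\mathcal F_{\tau'}$.
\end{lem}

\begin{proof}
Take $r$ large, and $j\equiv2\bmod4$ such that $[j-3r,j+3r]\subset[\tau4^i,\tau'4^i)$ for some $i$. We show that $\mathcal F_{\tau'}$ nearly determines $U_j$ and that $\mathcal F_\tau$ does not.

For an interval $[b,b']$ with $b\geq r+4$, the number $P-\sum_{m=b-r}^{b'}\delta_mB^m$ is congruent modulo $B^{b'+1}$ to $U$ plus an integer of size $O(B^{b-r})$. Outside a set of measure $O(B^{-r})$, it therefore has the same digits as $U$ in $[b,b']$, and the $\delta_m$ involved are determined by $u_{b-r},\ldots,u_{b'+r}$. Up to this error, then, the digits in $[b,b']$ are determined by $P$ and the digits in $[4(b-r),4(b'+r)+3]$. We iterate, starting from $\{j\}$ and using $r,r+1,r+2,\ldots$ in turn. After $l$ steps the interval lies in $4^l[j-3r,j+3r]\subset\mathcal N_{\tau'}$, and the total error is $O(B^{-r})$. By the reverse martingale theorem, $U_j$ agrees with an $\mathcal F_{\tau'}$-measurable function outside a set of measure $O(B^{-r})$.

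Now work on the base. Consider the binary tree with root $j$ in which the children of $m$ are $4m$ and $4m+1$. It is disjoint from $\mathcal N_\tau$. Call a vertex $m$ {\em closed} if $u_m$ is exceptional, or if $u_{m-1}$ is exceptional, or if $u_m$ is not exceptional and $U_m+\delta_m\in\{0,B\}$. For each of these three conditions, the probability that it holds at $k$ given vertices is at most $B^{-k}$; for the third, condition on the digits of index greater than $m$. The tree has at most $4^k$ minimal cutsets with $k$ vertices. So for every $l$, there is a path $j=j_0,\ldots,j_l$ with no closed vertex, except with probability $\sum_{k\geq1}(12B^{-1/3})^k\leq1/4$. Let $E_l$ be the event that such a path exists and that $u_{\lfloor j/4\rfloor}$ and $u_{\lfloor j/4\rfloor-1}$ are not exceptional. Its probability is at least $1/2$.

On $E_l$ take the leftmost such path. Change the last binary digit of $U_{4j_l}$, and for each $m$ on the path replace $U_m$ by $U_m+2\delta_m-1$, which is again a digit. No block changes its exceptional status, and each altered block is preceded by one which is not exceptional. So the only $\delta_m$ which change are those on the path, each becoming $1-\delta_m$; here we use $j\equiv2\bmod4$. Thus $U_m+\delta_m$ is unchanged for all $m\neq4j_l$. Our map is therefore an involution of $E_l$, and it preserves measure since it alters finitely many digits. It changes $U_j$, fixes the digits in $\mathcal N_\tau$, and changes $P$ by $\pm B^{4j_l}$. By Lusin's theorem, the probability that it changes a given integer-valued $\mathcal F_\tau$-measurable function tends to $0$ as $l\to\infty$. Such a function must then differ from $U_j$ on at least a quarter of the base. As $r$ is arbitrary, the lemma follows.
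\end{proof}

\begin{lem}\label{rigid}
The system $X$ is rigid.
\end{lem}

\begin{proof}
Let $j_0$ be written in base $4$ with $2k$ digits, all equal to $2$, and let $j_{i+1}=\lfloor j_i/4\rfloor$. Put $\Delta_0=B^{j_0}$. At step $i$ we add $\Delta_i$ to $U$, and let $-\Delta_{i+1}$ be the resulting change in $\sum\delta_mB^m$. This moves the point $\Delta_i-\Delta_{i+1}$ steps along its orbit. We show that, with probability tending to one as $k\to\infty$, we have $\Delta_k=0$ and no block of index less than $j_k/2$ is altered. It follows that $\sigma^{\Delta_0}\to\Id$ in measure. We may compute with independent uniform digits.

Let $w_i$ be the least $w\geq0$ such that $B^{j_i-w}$ divides $\Delta_i$ and $|\Delta_i|\leq B^{j_i+w}$. Call a block a {\em wall} if its top digit lies in $[2,B-4]$. A wall absorbs a carry and remains non-exceptional. So step $i$ reads and alters only the blocks with a digit of index in $[j_i-w_i,j_i+w_i]$, together with the further blocks up to the nearest wall on each side, and only the corresponding $\delta_m$ change.

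Suppose first that each step is run with fresh independent digits. The distance to a wall has mean at most $2$, so the conditional mean of $w_{i+1}$ is at most $w_i/4+7$. Hence every $w_i$ has mean at most $10$. Outside an event of probability $O(4^{-k})$, each step $i<k$ then involves only blocks of index in $[\frac34j_{i+1},\frac32j_{i+1}]$. These ranges are disjoint, so up to this error the true process has the same law.

Suppose that $w_i\leq w$. With conditional probability bounded below in terms of $w$, no block read at step $i$ is exceptional before or after the addition. Then $\Delta_{i+1}=\sum_{m\in H}\pm B^m$, for a set $H$ of indices within $w+2$ of $j_{i+1}$. If all digits read at the next step lie in $[2,B-4]$, there are no carries, and $\Delta_{i+2}$ has the same form, with $H$ replaced by a subset of
\[ \{\lfloor m/4\rfloor:\ m\in H,\ m\equiv0\text{ or }1\bmod4\}. \]
As all base $4$ digits of $j_0$ equal $2$, a bounded number of such steps empties $H$. So whenever $w_i\leq w$, the process has a chance at least $c(w)>0$ of reaching $0$ within a bounded time. With probability at least $1-20/w$ we have $w_i\leq w$ for half of the indices $i<k/2$. Letting $k\to\infty$ and then $w\to\infty$ completes the proof.
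\end{proof}

\begin{proof}[Proof of Theorem \ref{wild}]
Let $g$ be an eigenfunction of $X$ with eigenvalue $e^{2\pi i\omega}$. The points lying over the first of two consecutive $(m-1)$-tiles with letter $0$ form a set whose measure is bounded below. Approximating $g$ by locally constant functions, we see that $g\circ\sigma^{q^m}-g$ tends to $0$ in measure on these sets. So $q^m\omega\to0$ modulo one, and $\omega$ is a dyadic rational. Thus all eigenfunctions are functions of $P$, and are measurable with respect to every $\mathcal F_\tau$. By Lemma \ref{distinct} the family $(\mathcal F_\tau)$ is strictly increasing. Hence no $\mathcal F_\tau$ has discrete spectrum, and by Theorem \ref{known}(iv) no two are isomorphic. There are only countably many substitutions, and the last statement is Lemma \ref{rigid}.
\end{proof}

\end{document}
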